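\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,algorithm,algorithmic,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\m}[1]{\boldsymbol{#1}}
\newcommand{\twon}[1]{\|#1\|_2}
\newcommand{\frobn}[1]{\|#1\|_{\mathrm F}}
\newcommand{\nuc}[1]{\|#1\|_*}
\newcommand{\blk}[1]{\|#1\|_{\mathrm B}}
\newcommand{\kf}[2]{\|#1\|_{(#2)}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
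\newcommand{\cT}{\mathcal T}
\newcommand{\Xs}{\m X_\star}

\begin{document}

\title[Deterministic Low-Rank Matrix Sensing]{Deterministic Low-Rank Matrix Sensing with Near-Optimal Sample Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 15A29; Secondary 65K10, 90C25, 46B07, 94A12}
\keywords{Low-rank matrix sensing, derandomization, null space property, noncommutative Khintchine inequality, quadratic convergence}

\begin{abstract}
We construct, deterministically and in polynomial time, $\cO(rn\log^{18}(4n/r))$ rank-one measurements from which nuclear-norm minimization recovers every $n\times n$ matrix of rank at most $r$. Recovery is stable under model error, and noise is amplified by a factor that is only polylogarithmic in $n/r$. For the same measurements, the Riemannian Gauss-Newton method with a first-order initialization converges quadratically to every rank-$r$ matrix, whatever its condition number. To our knowledge, all earlier guarantees of this kind with nearly $rn$ measurements required a random sensing operator. The proof rests on an explicit matrix-valued Kashin frame. We obtain it by composing a robust rank condenser, built from Ramanujan rotations, with a derandomized noncommutative Khintchine inequality on a sample space of nearly linear size.
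\end{abstract}

\maketitle

\section{Introduction}

In matrix sensing, an unknown matrix $\Xs\in\bR^{n_1\times n_2}$ of rank $r$, or close to rank $r$, is observed through
\begin{equation}\label{eq:model}
\m y=\cA(\Xs)+\m e,\qquad \cA(\m X)=\big(\langle\m A_1,\m X\rangle,\dots,\langle\m A_m,\m X\rangle\big),\qquad \twon{\m e}\le\eta .
\end{equation}
Put $n:=\max\{n_1,n_2\}$. A dimension count shows that at least $r(n_1+n_2-r)\ge rn$ measurements are needed. The aim of the theory is to come close to this number with an efficient and stable algorithm.

For Gaussian sensing matrices this aim has been reached. Nuclear-norm minimization needs only $\cO(rn)$ measurements \cite{RFP,CP}. Among nonconvex methods, Wu, Cai, Xu and Yang \cite{WCXY} recently proved that the Riemannian Gauss-Newton (RGN) method with spectral initialization converges quadratically to a fixed $\Xs$ of condition number $\kappa$ from $\cO(rn\kappa^2)$ measurements. Convex recovery is also understood for random rank-one measurements \cite{CZ} and random Pauli measurements \cite{Liu}.

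None of these results exhibits a good operator. They show that most operators work, and no efficient test is known for the one actually drawn. Randomness is also essential to the proofs. For example, the linear dependence on $r$ in \cite{WCXY} comes from a decoupling argument based on Gaussian rotation invariance.

The known deterministic schemes are algebraic. Forbes and Shpilka \cite{FS} recover matrices of rank at most $r$ from $4rn$ explicit noiseless measurements, and they single out stability under noise as an important open question. Kech \cite{Kech} gives $\cO(rn)$ explicit measurements for positive semidefinite (PSD) matrices, with a stability constant for which no estimate is proved. Table \ref{tab:comparison} collects these guarantees. They leave a basic question open:
\begin{center}
\emph{Is stable and efficient low-rank recovery from nearly $rn$ measurements\\ possible without randomness?}
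\end{center}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.4}
\caption{Guarantees for matrix sensing, up to constants. Noise amplification refers to the normalization $\sum_i\frobn{\m A_i}^2\lesssim n_1n_2$, and $\ell=\lceil\log_2(4n/r)\rceil$.}
\label{tab:comparison}
\begin{tabular}{c|c|c|c|c}
\hline
Scheme & Deterministic & Samples & Matrices covered & Noise amplification\\
\hline\hline
Gaussian, convex \cite{CP} & no & $rn$ & all & $1$\\
Gaussian, RGN \cite{WCXY} & no & $rn\kappa^2$ & one fixed matrix & not treated\\
Pauli, convex \cite{Liu} & no & $rn\log^6 n$ & all & $1$\\
Algebraic \cite{FS} & yes & $rn$ & exactly low rank & not treated\\
Semidefinite \cite{Kech} & yes & $rn$ & PSD & not estimated\\
\hline
\textbf{This work} & \textbf{yes} & $rn\,\ell^{18}$ & \textbf{all} & $\ell^{7}$\\
\hline
\end{tabular}
\end{table}

\subsection{Our Contribution}
We show that the answer is yes. Throughout, let
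\[
\ell:=\lceil\log_2(4n/r)\rceil .
\]
We give a deterministic polynomial-time construction of
\[
m=\cO(rn\,\ell^{18})
\]
rank-one sensing matrices for which nuclear-norm minimization stably recovers all matrices that are close to rank $r$. For the same operator, a suitably initialized RGN method converges quadratically to every rank-$r$ matrix. There is no failure probability, and $m$ does not depend on $\kappa$. Since the overhead depends only on $n/r$, the sample complexity has the optimal order when the rank is proportional to the dimension.

The difficulty is the linear dependence on $r$. An argument that treats one singular vector at a time costs $r^2n$ measurements. We therefore spread out whole subspaces. We construct matrices $\m\Phi_1,\dots,\m\Phi_M$, each with $\cO(r)$ rows and with nearly $n$ rows in total, that on average retain a polylogarithmic fraction of the nuclear norm of \emph{every} $n\times r$ matrix. The measurements are the entries of $\m\Phi_i\Xs\m\Phi_j^T$ for a sparse set of pairs $(i,j)$. The two main ingredients are a robust rank condenser (Lemma \ref{lem:condenser}) and a Khintchine-type inequality for $D$ matrix coefficients that uses only $D\,\mathrm{polylog}\,D$ sample points, however large the matrices are (Lemma \ref{lem:khintchine}).

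\subsection{Related Work}
The closest deterministic results are \cite{FS,Kech}. The first builds on the rank-preserving matrices of Gabizon and Raz \cite{GR}, and our matrices $\m\Phi_i$ can be viewed as a numerically stable counterpart of those. Sampling from spherical designs reduces the randomness needed in phase retrieval but does not remove it \cite{GKK}. For sparse vectors, explicit restricted isometries have been studied at length; see \cite{BDFKK} and the recent work \cite{KM}. They do not control low-rank matrices, whose singular vectors are arbitrary.

For $r=1$, the property required of $\m\Phi_i$ amounts to a low-distortion embedding of $\ell_2$ into $\ell_1$, or dually to Kashin representations \cite{LV}. Explicit embeddings were given by Indyk \cite{Indyk} and by Guruswami, Lee and Razborov \cite{GLR}, and Fawzi, Hayden and Sen \cite{FHS} adapted the former to pure quantum states. From these works we take the idea of a recursion of doubly logarithmic depth driven by an uncertainty principle. Sampling flat factors along an expander or a spectral sparsifier comes from deterministic matrix completion \cite{HSS,BJ}. Our mixed-norm estimate is analogous to the $\ell_1$ restricted isometry property of \cite{BGIKS}.

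The noncommutative Khintchine inequality for the nuclear norm is due to Lust-Piquard and Pisier \cite{LPP}, and the method of truncating a dual witness appears in Haagerup and Musat \cite{HM}. Heavy-tailed coefficients are classical in $\ell_1$ embeddings \cite{JS} and have been used with limited independence in \cite{KNW}. Schechtman \cite{Sch} applied spectral sparsification to an auxiliary function space to embed subspaces of $L_p$ for even $p$. Our initialization is a restarted mirror descent in the spirit of \cite{DW}.

\subsection{Notation}
The singular values of $\m X$ are $\sigma_1(\m X)\ge\sigma_2(\m X)\ge\cdots$, continued by zeros. We write $\twon{\m X}$, $\frobn{\m X}$ and $\nuc{\m X}$ for the spectral, Frobenius and nuclear norms, and $\kf{\m X}{k}:=\sum_{i\le k}\sigma_i(\m X)$. A best rank-$r$ approximation, obtained by truncating the singular value decomposition (SVD), is $\cT_r(\m X)$. Scalar functions act on symmetric matrices through their eigenvalues. For $\m P\succeq\m 0$ we set
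\[
\psi(\m P):=\tr\min(\m P,1),
\]
which is monotone in the order $\preceq$. We write $[M]:=\{1,\dots,M\}$. The letter $C$ and the symbol $\lesssim$ refer to universal constants.

\subsection{Organization}
Section \ref{sec:alg} defines the sensing operator and the recovery algorithms. Section \ref{sec:theory} states the main theorems and derives them from a few lemmas. Section \ref{sec:impl} bounds the cost of the construction, and Section \ref{sec:conclusion} lists what remains open. The deferred proofs are in the appendices.

\section{Algorithm}\label{sec:alg}

\subsection{Preliminaries}

\subsubsection{Spectral sparsification}
Let $\Omega$ be a finite set. We write $\bE$ for the uniform average over $\Omega$, and $\bE_w f:=\sum_{\omega}w(\omega)f(\omega)$ for weights $w\ge0$.

\begin{lemma}[\cite{BSS}]\label{lem:BSS}
Let $\cF$ be a linear space of real functions on $\Omega$ and let $0<\epsilon\le1$. A deterministic algorithm, polynomial in $|\Omega|$ and $1/\epsilon$, finds weights $w\ge0$, at most $5\epsilon^{-2}\dim\cF$ of them nonzero, such that
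\[
\big|\bE_w\langle\m F,\m G\rangle-\bE\langle\m F,\m G\rangle\big|
\le\epsilon\big(\bE\frobn{\m F}^2\big)^{1/2}\big(\bE\frobn{\m G}^2\big)^{1/2}
\]
for all matrix-valued functions $\m F,\m G$ of equal size whose entries lie in $\cF$.
\end{lemma}

Indeed, \cite[Theorem 3.1]{BSS} with $d=\lceil4/\epsilon^2\rceil$ gives, after rescaling, weights for which the Gram matrix of an orthonormal basis of $\cF$ is within $2\sqrt d/(d+1)\le\epsilon$ of the identity in spectral norm. The matrix-valued form follows by summing over entries and applying the Cauchy--Schwarz inequality. We call $w$ an \emph{$\epsilon$-sparsifier} of $\cF$.

\subsubsection{Ramanujan rotations}
Let $p\equiv1\pmod4$ be prime. The $p+1$ integer quaternions of norm $p$ with odd positive real part define a family of rotations of $\bR^3$ that is closed under inversion. For odd $N'$, let $\m R_1,\dots,\m R_{p+1}\in\bR^{N'\times N'}$ be the orthogonal matrices by which they act on the real spherical harmonics of degree $(N'-1)/2$.

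\begin{lemma}[\cite{LPS}]\label{lem:LPS}
The map $\cR(\m Q):=\sum_x\m R_x\m Q\m R_x^T$ is self-adjoint, $\cR(\m I)=(p+1)\m I$, and $\frobn{\cR(\m Q)}\le2\sqrt p\,\frobn{\m Q}$ whenever $\tr\m Q=0$.
\end{lemma}

Lubotzky, Phillips and Sarnak prove that the sum of these rotations has norm at most $2\sqrt p$ on the spherical harmonics of each positive degree. Under conjugation, the traceless $N'\times N'$ matrices decompose into the harmonics of degrees $1,\dots,N'-1$, which gives the lemma. This is a standard way to build a quantum expander; see \cite{Harrow}.

\subsection{The sensing operator}\label{subsec:construction}
Fix $1\le r\le\min\{n_1,n_2\}$ and $0<\rho\le1$. The operator $\cA_{r,\rho}$ is built in three steps.

\subsubsection{Step 1: condensing}
We first define one round, for a dimension $N$ with $t:=N/r\ge1024$. By Lemma \ref{lem:arith} there are a prime $p\equiv1\pmod4$ in $[\sqrt t/4,\sqrt t/2]$ and, with $d:=p+1$, an orthogonal matrix $\m H\in\bR^{d\times d}$ whose entries satisfy $H_{xz}^2\le1/p$. Let $N'$ be the least odd integer with $dN'\ge N$, and let $\m\iota:\bR^N\to\bR^{dN'}$ append zeros. Define the orthogonal matrix
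\begin{equation}\label{eq:O}
\m O:=\diag(\m R_1,\dots,\m R_d)\,(\m H\otimes\m I_{N'})\,\diag(\m R_1,\dots,\m R_d).
\end{equation}
The round consists of $2d$ matrices of size $N'\times N$, namely the $d$ block rows of $\m\iota/\sqrt2$ and the $d$ block rows of $\m O\m\iota/\sqrt2$.

Start with $N=n$ and the family $\{\m I_n\}$. While $N\ge1024r$, multiply each member of the family on the left by each matrix of the round, and replace $N$ by $N'$. Let $h$ be the number of rounds, $b$ the final dimension, and
\[
\m E_1,\dots,\m E_D\in\bR^{b\times n}
\]
the final family, listed with multiplicity.

\subsubsection{Step 2: mixing}
Let $J$ be the least positive integer with $4^J\ge800\cdot5^hDJ$. Let $\mathbb F$ be the smallest field of characteristic two with at least $\max\{D,2\cdot4^J\}$ elements. Fix a function $g:\mathbb F\to\bR$ that takes each of the values $2^j$ and $-2^j$ on a fraction $4^{-j}/2$ of $\mathbb F$, for $j\in[J]$, and vanishes elsewhere. Choose distinct $z_1,\dots,z_D\in\mathbb F$, and on $\Omega=\mathbb F^2$ set
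\[
\xi_x(u,v):=g(u+vz_x),\qquad x\in[D].
\]
These variables are symmetric and pairwise independent, with $\bE\xi_x^2=J$.

Let $w$ be a $(400J)^{-1}$-sparsifier of the span of the constant function and the indicators of the events $\{\xi_x=2^j\}$ and $\{\xi_x=-2^j\}$, for $x\in[D]$ and $j\in[J]$. Let $M_0$ be the size of its support, $c_\omega:=\lceil M_0w(\omega)\rceil$, and $M:=\sum_\omega c_\omega$. Form $\m\phi\in\bR^{M\times D}$ by listing, for each $\omega$ in the support, $c_\omega$ copies of the row
\begin{equation}\label{eq:rows}
\frac{Mw(\omega)}{c_\omega\sqrt{6J}}\big(\xi_1(\omega),\dots,\xi_D(\omega)\big).
\end{equation}
Finally, set
\begin{equation}\label{eq:Phi}
\m\Phi_i:=\sum_{x=1}^D\phi_{ix}\m E_x\quad(i\in[M]),\qquad
\beta:=\frac1{800\cdot5^hJ},\qquad
K:=\frac2\beta\Big(1+\Big\lceil\log_2\frac4{\beta^2}\Big\rceil\Big).
\end{equation}

\subsubsection{Step 3: selecting pairs}
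Let $\m\Phi_i'$ and $\m\Phi_i''$ consist of the first $n_1$ and the first $n_2$ columns of $\m\Phi_i$. On $\Omega=[M]^2$, take the span of all functions of $i$ alone, all functions of $j$ alone, and the function $(i,j)\mapsto\frobn{\m\Phi'_i}\frobn{\m\Phi''_j}$. Its dimension is at most $2M$. Let $(w_{ij})$ be a $(\rho/K^2)$-sparsifier of this space, and define
\begin{equation}\label{eq:A}
\cA_{r,\rho}(\m X):=\Big(\sqrt{w_{ij}/2}\;\m\Phi_i'\m X\m\Phi_j''^{\,T}\Big)_{(i,j):\,w_{ij}>0}.
\end{equation}
Every entry of every $b\times b$ block is one measurement, and its sensing matrix has rank at most one. On the space of measurements we also use the norm
\[
\blk{(\m Y_{ij})}:=\sum_{i,j}\sqrt{2w_{ij}}\,\nuc{\m Y_{ij}},
\qquad\text{so that}\qquad
\blk{\cA_{r,\rho}(\m X)}=\sum_{i,j}w_{ij}\nuc{\m\Phi_i'\m X\m\Phi_j''^{\,T}}.
\]

\subsection{Recovery algorithms}
The first decoder is the usual convex program
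\begin{equation}\label{eq:NNM}
\min_{\m X}\ \nuc{\m X}\qquad\text{subject to}\qquad\twon{\cA(\m X)-\m y}\le\eta .
\end{equation}
The second, Algorithm \ref{alg:RGN}, is meant for noiseless data. Its last loop is the RGN iteration analyzed in \cite{WCXY}. There $T_t$ denotes the tangent space to the manifold of rank-$r$ matrices at $\m X_t$, and each of its elements has rank at most $2r$.

\begin{algorithm}
\caption{RGN for the operator $\cA=\cA_{r,1/24}$}\label{alg:RGN}
\begin{algorithmic}[1]
\STATE Set $\m Y_0=\m 0$, $\Delta_0=4K^2\blk{\m y}$, $\Gamma=512K^2n\sqrt r$ and $s=0$
\WHILE{$\sigma_r(\m Y_s)<4\Gamma\Delta_s$}
\STATE Use the first-order method of Lemma \ref{lem:mirror} to find $\m Z$ with\\ $\nuc{\m Z}\le\Delta_s$ and $\blk{\cA(\m Y_s+\m Z)-\m y}\le\Delta_s/(24K^2)$
\STATE Set $\m Y_{s+1}=\cT_r(\m Y_s+\m Z)$ and $\Delta_{s+1}=\Delta_s/2$, and increase $s$ by one
\ENDWHILE
\STATE Set $\m X_0=\m Y_s$
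\FOR{$t=0,1,\dots$}
\STATE Let $\m W_{t+1}$ minimize $\twon{\cA(\m W)-\m y}$ over $\m W\in T_t$, and set $\m X_{t+1}=\cT_r(\m W_{t+1})$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\section{Theoretical Guarantee}\label{sec:theory}

\subsection{Main Result}
The cost of the construction counts arithmetic operations, comparisons and square roots.

\begin{theorem}\label{thm:main}
Let $1\le r\le\min\{n_1,n_2\}$. The operator $\cA=\cA_{r,1/24}$ is computed deterministically in $n^{\cO(1)}$ operations. Its sensing matrices have rank at most one and satisfy
\[
m\le C\,rn\,\ell^{18},\qquad\sum_{i=1}^m\frobn{\m A_i}^2\le n_1n_2 .
\]
\begin{enumerate}[label=(\alph*)]
\item For every $\Xs\in\bR^{n_1\times n_2}$ and every $\m y$ as in \eqref{eq:model}, each solution $\hat{\m X}$ of \eqref{eq:NNM} obeys
\[
\nuc{\hat{\m X}-\Xs}\le4\nuc{\Xs-\cT_r(\Xs)}+C\ell^7\sqrt r\,\eta .
\]
\item For every $\Xs$ of rank $r$, with $\kappa=\sigma_1(\Xs)/\sigma_r(\Xs)$ and $\m y=\cA(\Xs)$, the while loop of Algorithm \ref{alg:RGN} ends after $\cO(\log(2n\kappa))$ passes of $\cO(\ell^{14}\log(2n))$ first-order steps each, and
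\[
\frobn{\m X_t-\Xs}\le2^{-2^t}\sigma_r(\Xs)\qquad\text{for all }t\ge0 .
\]
\end{enumerate}
\end{theorem}

Stacking several of these operators gives the Frobenius-norm bound familiar from Gaussian sensing.

\begin{theorem}\label{thm:frob}
Let $1\le r\le\min\{n_1,n_2\}$. One can compute deterministically, in $n^{\cO(1)}$ operations, $m\le Crn\log^{20}(4n)$ sensing matrices of rank at most one with $\sum_i\frobn{\m A_i}^2\le n_1n_2$ and the following property. For every $\Xs$ and every $\m y$ as in \eqref{eq:model}, each solution of \eqref{eq:NNM} obeys
\[
\frobn{\hat{\m X}-\Xs}\le\frac5{\sqrt r}\nuc{\Xs-\cT_r(\Xs)}+C\log^8(4n)\,\eta .
\]
\end{theorem}

Both theorems are proved in Section \ref{subsec:proof}. Their sample sizes and noise terms are optimal up to the logarithmic factors.

\emph{Sample complexity.} The lower bound is $rn$. For every $\delta\in(0,1)$, Theorem \ref{thm:main} gives at most $\delta n^2$ explicit measurements that stably recover all $n\times n$ matrices of rank at most $c\delta n/\log^{18}(2/\delta)$, where $c>0$ is universal.

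\emph{Stability.} Let $\cA$ be any operator with $\sum_i\frobn{\m A_i}^2\le n_1n_2$. Averaging over all $\m X$ with $r$ singular values equal to one and the rest zero, we find such an $\m X$ with $\twon{\cA(\m X)}^2\le r$. Both matrices $\pm\eta\m X/\sqrt r$ are consistent with $\m y=\m 0$. Hence every decoder has worst-case error at least $\sqrt r\,\eta$ in nuclear norm and at least $\eta$ in Frobenius norm.

\subsection{Preliminaries for the Proof}
We work with a robust null space property in place of the restricted isometry property. The following reduction is standard; see \cite{KKRT}.

\begin{lemma}\label{lem:cone}
Suppose that $\kf{\m Z}r\le\frac14\nuc{\m Z}+a\twon{\cA(\m Z)}$ for all $\m Z$. Then, under \eqref{eq:model}, each solution of \eqref{eq:NNM} satisfies $\nuc{\hat{\m X}-\Xs}\le4\nuc{\Xs-\cT_r(\Xs)}+8a\eta$.
\end{lemma}

\begin{proof}
Put $\m Z=\hat{\m X}-\Xs$, so that $\twon{\cA(\m Z)}\le2\eta$. By optimality and Lemma \ref{lem:mirsky},
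\[
\nuc{\Xs}\ge\nuc{\Xs+\m Z}\ge\sum_{i\le r}\big(\sigma_i(\Xs)-\sigma_i(\m Z)\big)+\sum_{i>r}\big(\sigma_i(\m Z)-\sigma_i(\Xs)\big).
\]
This rearranges to $\nuc{\m Z}\le2\kf{\m Z}r+2\nuc{\Xs-\cT_r(\Xs)}$. Now insert the hypothesis.
\end{proof}

\subsection{Main Idea of the Proof}
Let $\m U$ and $\m V$ contain the leading $r$ singular vectors of $\m Z$, so that $\kf{\m Z}r=\langle\m Z,\m U\m V^T\rangle$. To verify the hypothesis of Lemma \ref{lem:cone}, we approximate $\m U\m V^T$ in spectral norm by a combination of sensing matrices. Accuracy $\rho$ costs a factor $\rho^{-2}$ in Lemma \ref{lem:BSS}. Approximating the $r$ rank-one terms separately would therefore cost a factor $r^2$. The next lemma lets us handle $\m U$ as a whole.

\begin{lemma}[Matrix-valued Kashin frame]\label{lem:frame}
We have $b\le1024r$, $Mb\lesssim n\ell^4$ and $K\lesssim\ell^{7/2}$. Moreover,
\begin{equation}\label{eq:frame}
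\frac1M\sum_{i=1}^M\m\Phi_i^T\m\Phi_i\preceq\m I_n,
\qquad
\frac1M\sum_{i=1}^M\nuc{\m\Phi_i\m W}\ge\frac{\nuc{\m W}}K\quad\text{for all }\m W\in\bR^{n\times r}.
\end{equation}
\end{lemma}

\begin{proof}
See Appendix \ref{app:frame}.
\end{proof}

The main case of \eqref{eq:frame} is that of a matrix $\m U$ with $k\le r$ orthonormal columns. Cut $\m U$ into slices $\m E_x\m U$ with about $r$ rows each. We want a typical combination $\sum_x\phi_{ix}\m E_x\m U$ to have about $k$ singular values of order one. There are two obstacles.
\begin{enumerate}[label=(\roman*)]
\item All slices may have nearly the same low-dimensional column space. Then every combination is close to a matrix of small rank.
\item We can afford only about $D$ combinations of $D$ slices. The usual fourth-moment proof of Khintchine's inequality uses four-wise independence, and thus about $D^2$ combinations.
\end{enumerate}

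\subsubsection{A rank condenser for Obstacle (i)}
Each round of Step 1 slices in two ways, before and after the rotation $\m O$. By Lemma \ref{lem:LPS}, a subspace cannot collapse under both. A round replaces $N/r$ by roughly its square root at a constant cost, so the total loss is a power of $\ell$.

\begin{lemma}\label{lem:condenser}
Step 1 terminates with $r\le b<1024r$, $2^h\le\ell$, $Db\le2\ell n$ and $\sum_x\m E_x^T\m E_x=\m I_n$. If $\m U\in\bR^{n\times k}$ has orthonormal columns and $k\le r$, then
\[
\psi\Big(\sum_{x}\m E_x\m U\m U^T\m E_x^T\Big)\ge5^{-h}k .
\]
\end{lemma}

\begin{proof}
See Appendix \ref{app:condenser}.
\end{proof}

\subsubsection{Heavy-tailed coefficients for Obstacle (ii)}
Because the variables $\xi_x$ have heavy tails, a singular value $\sigma$ of a slice is boosted to a fixed large size with probability proportional to $\sigma^2$. The boosted singular vectors are typically almost orthogonal, so they certify a large nuclear norm. Almost-orthogonality involves only pairs of slices. It is expressed by quadratic forms on a function space of dimension $\cO(DJ)$, and therefore survives sparsification.

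\begin{lemma}\label{lem:khintchine}
The matrix $\m\phi$ of Step 2 satisfies $M\lesssim DJ^3$ and $\m\phi^T\m\phi\preceq M\m I_D$. Let $\m B_1,\dots,\m B_D$ be matrices of equal size with $k$ columns such that
\[
\sum_x\m B_x^T\m B_x\preceq\m I,\qquad\sum_x\m B_x\m B_x^T\preceq\m I,\qquad
\Lambda:=\sum_x\frobn{\m B_x}^2\ge800\,DJ4^{-J}k .
\]
Then
\[
\frac1M\sum_{i=1}^M\Big\|\sum_x\phi_{ix}\m B_x\Big\|_*\ge\frac\Lambda{800J}.
\]
\end{lemma}

\begin{proof}
See Appendix \ref{app:khintchine}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:frob}}\label{subsec:proof}
We first turn Lemma \ref{lem:frame} into a null space property.

\begin{lemma}\label{lem:NSP}
The operator $\cA=\cA_{r,\rho}$ has $m\lesssim\rho^{-2}rn\ell^{18}$ and $\sum_i\frobn{\m A_i}^2\le n_1n_2$. For all $\m Z\in\bR^{n_1\times n_2}$,
\begin{align}
\kf{\m Z}r&\le\rho\nuc{\m Z}+K^2\blk{\cA(\m Z)},\label{eq:NSP}\\
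\blk{\cA(\m Z)}&\le\min\big\{2\nuc{\m Z},\ 64\sqrt r\,\twon{\cA(\m Z)}\big\}.\label{eq:upper}
\end{align}
\end{lemma}

\begin{proof}
In this proof $\bE$ and $\bE_w$ refer to Step 3. Padding with zeros shows that \eqref{eq:frame} also holds for $(\m\Phi_i')$ and $(\m\Phi_j'')$, in dimensions $n_1$ and $n_2$. Lemmas \ref{lem:BSS} and \ref{lem:frame} give $m\le10\rho^{-2}K^4Mb^2\lesssim\rho^{-2}rn\ell^{18}$ and
\[
\sum_i\frobn{\m A_i}^2=\tfrac12\bE_w\frobn{\m\Phi_i'}^2\frobn{\m\Phi_j''}^2\le\bE\frobn{\m\Phi_i'}^2\frobn{\m\Phi_j''}^2\le n_1n_2 .
\]

Let $\m U$ and $\m V$ contain the leading $r$ left and right singular vectors of $\m Z$. Equip $(\bR^{b\times r})^M$ with the norm $\frac1M\sum_i\nuc{\cdot}$. By \eqref{eq:frame}, the functional $(\m\Phi_i'\m W)_i\mapsto\langle\m U,\m W\rangle$ is well defined on a subspace and has norm at most $K$ there. Extend it by the Hahn--Banach theorem, and do the same for $\m V$. This yields $\m U_i,\m V_j\in\bR^{b\times r}$ with
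\[
\m U=\frac1M\sum_i\m\Phi_i'^{\,T}\m U_i,\qquad\m V=\frac1M\sum_j\m\Phi_j''^{\,T}\m V_j,\qquad\twon{\m U_i},\twon{\m V_j}\le K .
\]
Put $\m Y:=\bE_w\,\m\Phi_i'^{\,T}\m U_i\m V_j^T\m\Phi_j''$. For unit vectors $\m u,\m v$, let $\m f(i):=\m U_i^T\m\Phi_i'\m u$ and $\m g(j):=\m V_j^T\m\Phi_j''\m v$. Both $\bE\twon{\m f}^2$ and $\bE\twon{\m g}^2$ are at most $K^2$, so Lemma \ref{lem:BSS} gives
\[
\big|\m u^T(\m Y-\m U\m V^T)\m v\big|=\big|\bE_w\langle\m f,\m g\rangle-\bE\langle\m f,\m g\rangle\big|\le\rho .
\]
Thus $\twon{\m Y-\m U\m V^T}\le\rho$, and
\[
\kf{\m Z}r=\langle\m Z,\m U\m V^T\rangle\le\rho\nuc{\m Z}+\bE_w\big\langle\m\Phi_i'\m Z\m\Phi_j''^{\,T},\m U_i\m V_j^T\big\rangle\le\rho\nuc{\m Z}+K^2\blk{\cA(\m Z)} .
\]

For unit vectors, Lemma \ref{lem:BSS} also gives $\blk{\cA(\m u\m v^T)}=\bE_w\twon{\m\Phi_i'\m u}\twon{\m\Phi_j''\m v}\le2$. Summing over an SVD proves the first bound in \eqref{eq:upper}. Since $\sum w_{ij}\le2$ and the blocks are $b\times b$, the Cauchy--Schwarz inequality gives $\blk{\cdot}\le2\sqrt b\,\twon{\cdot}$, which proves the second.
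\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The size and normalization of $\cA$ are given by Lemma \ref{lem:NSP}, and the operation count is checked in Section \ref{sec:impl}. Part (a) follows from Lemmas \ref{lem:cone} and \ref{lem:NSP} with $a=64K^2\sqrt r$.

For part (b), write $\sigma:=\sigma_r(\Xs)$. If $\rank(\m Z)\le3r$, then $\nuc{\m Z}\le3\kf{\m Z}r$, and \eqref{eq:NSP} with $\rho=1/24$ yields
\begin{equation}\label{eq:lower}
\nuc{\m Z}\le4K^2\blk{\cA(\m Z)}\le256K^2\sqrt r\,\twon{\cA(\m Z)} .
\end{equation}

\textbf{Stage 1: initialization.} We claim that $\nuc{\m Y_s-\Xs}\le\Delta_s$. For $s=0$ this is \eqref{eq:lower}. Suppose that it holds for some $s$. The convex function $\m Z\mapsto\blk{\cA(\m Y_s+\m Z)-\m y}$ is $2$-Lipschitz in nuclear norm by \eqref{eq:upper}, and it vanishes at $\Xs-\m Y_s$. Lemma \ref{lem:mirror} therefore finds the required $\m Z$ in $\cO(K^4\log(2n))$ steps. The matrix $\m G:=\m Y_s+\m Z-\Xs$ has $\nuc{\m G}\le2\Delta_s$, so \eqref{eq:NSP} gives $\kf{\m G}r\le\Delta_s/8$. By Lemma \ref{lem:mirsky} and the triangle inequality,
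\[
\nuc{\m Y_{s+1}-\Xs}=\kf{\m Y_{s+1}-\Xs}{2r}\le2\kf{\m G}{2r}\le4\kf{\m G}r\le\Delta_s/2 .
\]
This proves the claim. In particular, $|\sigma_r(\m Y_s)-\sigma|\le\Delta_s$.

The loop has stopped by the time $\Delta_s\le\sigma/(5\Gamma)$. Since $\Delta_0\le8K^2r\kappa\sigma$, this takes $\cO(\log(2n\kappa))$ passes. At the stopping time $\sigma\ge(4\Gamma-1)\Delta_s$, and hence $\frobn{\m X_0-\Xs}\le\sigma/(2\Gamma)$.

\textbf{Stage 2: quadratic convergence.} Put $e_t:=\Gamma\frobn{\m X_t-\Xs}/\sigma$ and suppose that $e_t\le1/2$. Then $\m X_t$ has rank exactly $r$, and $\m W_{t+1}-\Xs$ has rank at most $3r$. The normalization of $\cA$ implies $\twon{\cA(\m Z)}\le n\frobn{\m Z}$. Using \eqref{eq:lower}, the optimality of $\m W_{t+1}$ and Lemma \ref{lem:wei}, we obtain
\begin{align*}
\frobn{\m X_{t+1}-\Xs}\le2\frobn{\m W_{t+1}-\Xs}
&\le512K^2\sqrt r\,\twon{\cA(\m W_{t+1}-\Xs)}\\
&\le512K^2\sqrt r\,\twon{\cA(\cP_{T_t}\Xs-\Xs)}
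\le\frac\Gamma\sigma\frobn{\m X_t-\Xs}^2 .
\end{align*}
Thus $e_{t+1}\le e_t^2$, and $e_t\le2^{-2^t}$ by induction. Since $\Gamma\ge1$, part (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frob}]
Let $L:=\lfloor\log_2r\rfloor+1$ and $\ell_0:=\lceil\log_2(4n)\rceil\ge L$. For $k\in\{1,2,4,\dots,2^{L-1}\}$ put $\rho_k:=\frac14\sqrt{k/(rL)}$, and let $\cA$ be the stack of the operators $L^{-1/2}\cA_{k,\rho_k}$. By Lemma \ref{lem:NSP}, it has $\cO(L^2rn\ell_0^{18})$ measurements and the stated normalization. The same lemma gives, for each such $k$,
\[
\sqrt k\,\sigma_k(\m Z)\le\frac{\kf{\m Z}k}{\sqrt k}\le\frac{\nuc{\m Z}}{4\sqrt{rL}}+C\ell_0^7\twon{\cA_{k,\rho_k}(\m Z)} .
\]
Since $\frobn{\cT_r(\m Z)}^2\le\sum_kk\,\sigma_k(\m Z)^2$, Minkowski's inequality yields
\begin{equation}\label{eq:FNSP}
\frobn{\cT_r(\m Z)}\le\frac{\nuc{\m Z}}{4\sqrt r}+C\ell_0^8\twon{\cA(\m Z)} .
\end{equation}
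Hence Lemma \ref{lem:cone} applies with $a=C\ell_0^8\sqrt r$. Also $\frobn{\m Z-\cT_r(\m Z)}^2\le\sigma_r(\m Z)\nuc{\m Z}\le\nuc{\m Z}^2/r$. Together with \eqref{eq:FNSP}, this gives $\frobn{\m Z}\le\frac5{4\sqrt r}\nuc{\m Z}+2C\ell_0^8\eta$ for $\m Z=\hat{\m X}-\Xs$. Inserting the bound of Lemma \ref{lem:cone} finishes the proof.
\end{proof}

\section{Implementation}\label{sec:impl}

\subsection{Computational complexity}
Step 1 has at most $\log_2\ell$ rounds, and every matrix in it has $\cO(n)$ rows and columns. The prime $p$ is found by trial division. The rotations have rational entries, and the matrices $\m R_x$ are obtained by Gram--Schmidt orthogonalization of harmonic polynomials in three variables of degree less than $n$.

In Step 2, the minimality of $J$ gives $4^J\le3200\cdot5^hDJ$. By Lemma \ref{lem:condenser}, the field $\mathbb F$ has $n^{\cO(1)}$ elements, so it can be built by exhaustive search. Steps 2 and 3 each make one call to Lemma \ref{lem:BSS}, with $|\Omega|$ and $1/\epsilon$ polynomial in $n/\rho$. The whole construction thus takes $(n/\rho)^{\cO(1)}$ operations.

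The operator is stored through the matrices $\m\Phi_i$, which have $\cO(n^2\ell^4)$ entries in total, and the weights $w_{ij}$. Applying $\cA$ or its adjoint costs $\cO(n^3\ell^4+mn)$ operations. A first-order step consists of one application of each, an SVD of each $b\times b$ block, and one matrix exponential.

\subsection{Finite precision}
Let $\cA=\cA_{r,1/24}$, and let $\tilde\cA$ satisfy $\twon{(\tilde\cA-\cA)(\m Z)}\le\frobn{\m Z}/(512K^2\sqrt r)$ for all $\m Z$. Lemma \ref{lem:NSP} gives $\kf{\m Z}r\le\frac16\nuc{\m Z}+64K^2\sqrt r\,\twon{\tilde\cA(\m Z)}$. Therefore Theorem \ref{thm:main}(a) persists when the two factors of each sensing matrix are rounded to $\cO(\log(2n))$ bits per entry.

\section{Conclusion}\label{sec:conclusion}
Randomness is not needed for stable low-rank recovery with a number of measurements that is linear in $rn$ up to logarithms. A single explicit family of rank-one measurements serves all matrices, for nuclear-norm minimization and for a quadratically convergent Gauss-Newton method.

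The result is asymptotic. We have not optimized the constants or the exponent $18$, and the bound improves on $n^2$ only when $n/r$ exceeds a large absolute constant. It remains open whether the logarithmic overhead can be removed when $r=o(n)$. We also do not obtain the two-sided restricted isometry property in Frobenius norm. An explicit operator with that property would derandomize the analysis of many other nonconvex methods.

\appendix

\section{Preliminary Lemmas}

\begin{lemma}[\cite{Breusch,Paley}]\label{lem:arith}
For every real $x\ge7$, the interval $[x,2x]$ contains a prime $p\equiv1\pmod4$. For each such prime, Paley's conference matrix $\m C\in\{0,\pm1\}^{(p+1)\times(p+1)}$, formed from the Legendre symbol modulo $p$, satisfies $\m C\m C^T=p\m I$.
\end{lemma}

In Step 1 we take $\m H=\m C/\sqrt p$.

\begin{lemma}[{Mirsky; see \cite[Chapter IV]{Bhatia}}]\label{lem:mirsky}
For matrices of equal size, $\sum_i|\sigma_i(\m X)-\sigma_i(\m Z)|\le\nuc{\m X\pm\m Z}$. Moreover, $\cT_r(\m X)$ is a closest matrix of rank at most $r$ to $\m X$ in every unitarily invariant norm.
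\end{lemma}

\begin{lemma}[{\cite[Lemma 4.1]{Wei}}]\label{lem:wei}
If $\m X$ and $\m Z$ have rank $r$ and $\cP_T$ projects orthogonally onto the tangent space at $\m X$, then $\frobn{\m Z-\cP_T\m Z}\le\frobn{\m X-\m Z}^2/\sigma_r(\m Z)$.
\end{lemma}

The next lemma is the matrix multiplicative weights method \cite{AK}. We include its short proof to specify the iteration.

\begin{lemma}\label{lem:mirror}
Let $f$ be convex on $\bR^{n_1\times n_2}$ and $2$-Lipschitz in nuclear norm. Suppose that $f(\m Z_\star)=0$ for some $\m Z_\star$ with $\nuc{\m Z_\star}\le\Delta$, where $\Delta>0$, and let $0<\theta\le1$. Then $N=\lceil16\theta^{-2}\ln(2n)\rceil$ subgradient steps produce $\m Z$ with $\nuc{\m Z}\le\Delta$ and $f(\m Z)\le\theta\Delta$.
\end{lemma}

\begin{proof}
Write $\cD(\m G):=\left[\begin{smallmatrix}\m 0&\m G\\ \m G^T&\m 0\end{smallmatrix}\right]$ and $\alpha:=\theta/8$, and start from $\m\Theta_1=\m 0$. At step $j$, put $\m P_j:=e^{\cD(\m\Theta_j)}/\tr e^{\cD(\m\Theta_j)}$, and let $\m Z_j$ be $2\Delta$ times the upper right block of $\m P_j$. Take a subgradient $\m G_j$ of $f$ at $\m Z_j$ and set $\m\Theta_{j+1}:=\m\Theta_j-\alpha\m G_j$.

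For every $\m G$ we have $\langle\m Z_j,\m G\rangle=\Delta\langle\m P_j,\cD(\m G)\rangle\le\Delta\twon{\m G}$, so $\nuc{\m Z_j}\le\Delta$. Also $\twon{\m G_j}\le2$. The Golden--Thompson inequality and the bound $e^{-x}\le1-x+x^2$ for $|x|\le1$ give
\[
\ln\tr e^{\cD(\m\Theta_{j+1})}\le\ln\tr e^{\cD(\m\Theta_j)}-\frac\alpha\Delta\langle\m Z_j,\m G_j\rangle+4\alpha^2 .
\]
Sum over $j\le N$ and use $\ln\tr e^{\cD(\m\Theta_{N+1})}\ge\twon{\m\Theta_{N+1}}\ge-\frac\alpha\Delta\sum_j\langle\m Z_\star,\m G_j\rangle$. By convexity,
\[
\min_{j\le N}f(\m Z_j)\le\frac1N\sum_j\langle\m G_j,\m Z_j-\m Z_\star\rangle\le\Delta\Big(\frac{\ln(2n)}{\alpha N}+4\alpha\Big)\le\theta\Delta .\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{lem:condenser}}\label{app:condenser}

\subsection{One round}
Let $t=N/r\ge1024$. Since $8\le\sqrt t/4\le p\le\sqrt t/2$, we have $d\le9p/8\le\sqrt t$ and $d^3\le2p^3\le pt$. Together with $N/d\le N'\le N/d+2$ and $N\ge t$, this gives
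\begin{equation}\label{eq:dims}
r\le N'\le5r\sqrt t,\qquad dN'\le N(1+2/\sqrt t),\qquad d^2r\le pN' .
\end{equation}
Let $\m C_1,\dots,\m C_{2d}$ be the matrices of the round, and put $\cN(\m P):=\sum_x\m C_x\m P\m C_x^T$. Since $\m O$ is orthogonal, $\sum_x\m C_x^T\m C_x=\m I_N$. Thus $\cN$ preserves the trace as well as the order $\preceq$. We claim that
\begin{equation}\label{eq:oneround}
\psi(\cN(\m P))\ge\tfrac15\tr\m P\qquad\text{whenever }\m 0\preceq\m P\preceq\m I\text{ and }\tr\m P\le r .
\end{equation}

We may assume that $s:=\tr\m P>0$. Let $\m Q$ project onto the eigenspaces of $\cN(\m P)$ with eigenvalues larger than one, and let $q$ be its rank. Then $q\le s\le r$. With the projections $\m\Pi_1:=\m I_d\otimes\m Q$ and $\m\Pi_2:=\m O^T\m\Pi_1\m O$, we have
\begin{equation}\label{eq:psi}
\psi(\cN(\m P))=q+s-\langle\m Q,\cN(\m P)\rangle
=q+s-\tfrac12\big\langle\m\iota\m P\m\iota^T,\m\Pi_1+\m\Pi_2\big\rangle .
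\end{equation}
The $(x,z)$ block of $\m O$ is $H_{xz}\m R_x\m R_z$. Split $\m Q$ into $(q/N')\m I$ and a traceless part. Lemma \ref{lem:LPS} and \eqref{eq:dims} then give
\begin{align*}
\tr(\m\Pi_1\m\Pi_2)=\sum_{x,z}H_{xz}^2\frobn{\m Q\m R_x\m R_z\m Q}^2
&\le\frac1p\langle\m Q,\cR^2(\m Q)\rangle\\
&=\frac1p\frobn{\cR(\m Q)}^2\le4q+\frac{d^2q^2}{pN'}\le5q .
\end{align*}
Write $\m\Pi_i=\m W_i\m W_i^T$, where $\m W_i$ has orthonormal columns. The nonzero eigenvalues of $\m\Pi_1+\m\Pi_2$ are those of the Gram matrix of $[\m W_1\ \m W_2]$, whose eigenvalues are $1\pm\sigma_j(\m W_1^T\m W_2)$. Hence the positive part of $\m\Pi_1+\m\Pi_2-\m I$ has squared Frobenius norm $\tr(\m\Pi_1\m\Pi_2)\le5q$. Since $\frobn{\m P}^2\le s$,
\[
\big\langle\m\iota\m P\m\iota^T,\m\Pi_1+\m\Pi_2\big\rangle\le s+\sqrt{5qs}.
\]
If $q\ge s/5$, then \eqref{eq:oneround} follows from $\psi(\cN(\m P))\ge q$. Otherwise $q=u^2s/5$ with $0\le u<1$, and \eqref{eq:psi} gives
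\[
\frac{\psi(\cN(\m P))}s\ge\frac{u^2}5+\frac{1-u}2=\frac15+(1-u)\Big(\frac12-\frac{1+u}5\Big)\ge\frac15 .
\]

\subsection{Iterating}
If $h=0$, then $D=1$, $b=n$, $\m E_1=\m I_n$, and the lemma is immediate. Otherwise, index the rounds by $j=0,1,\dots$, with parameters $N_j,t_j,d_j$ and maps $\cN_j$. By \eqref{eq:dims},
\[
t_{j+1}\le t_j/4,\qquad\log_2(t_{j+1}/25)\le\tfrac12\log_2(t_j/25).
\]
So the process terminates, with $r\le b<1024r$. Since $t_{h-1}\ge1024$, we have $5\le2^{1-h}\log_2t_0$, whence $2^h\le\ell$. Also $\sum_{j<h}2/\sqrt{t_j}\le1/8$, and therefore
\[
Db=2^hn\prod_{j<h}\frac{d_jN_{j+1}}{N_j}\le e^{1/8}\,2^hn\le2\ell n .
\]
The identity $\sum_x\m E_x^T\m E_x=\m I_n$ is preserved by each round.

Put $\m P_0:=\m U\m U^T$ and $\m P_{j+1}:=\min(\cN_j(\m P_j),1)$. Every $\m P_j$ satisfies the hypotheses of \eqref{eq:oneround}, so $\tr\m P_h\ge5^{-h}k$. Since $\m P_{j+1}\preceq\cN_j(\m P_j)$, induction gives $\m P_h\preceq\sum_x\m E_x\m U\m U^T\m E_x^T$. Finally, $\psi$ is monotone and $\psi(\m P_h)=\tr\m P_h$. \qed

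\section{Proof of Lemma \ref{lem:khintchine}}\label{app:khintchine}

Here $\bE$ and $\bE_w$ refer to Step 2. Put $\tau:=20\sqrt J$ and $\epsilon:=\tau^{-2}$, so that $w$ is an $\epsilon$-sparsifier. Write $\m\xi:=(\xi_1,\dots,\xi_D)^T$ and $\m S:=\sum_x\xi_x\m B_x$.

Lemma \ref{lem:BSS} gives $M_0\lesssim DJ^3$, $\sum_\omega w(\omega)\le2$ and $\bE_w\m\xi\m\xi^T\preceq2J\m I$. Hence $M\le3M_0$ and $Mw(\omega)/c_\omega\le3$. By \eqref{eq:rows},
\[
\frac1M\m\phi^T\m\phi\preceq\frac3{6J}\bE_w\m\xi\m\xi^T\preceq\m I,
\qquad
\frac1M\sum_i\Big\|\sum_x\phi_{ix}\m B_x\Big\|_*=\frac{\bE_w\nuc{\m S}}{\sqrt{6J}} .
\]
Since $16\tau\sqrt{6J}\le800J$, it remains to prove that
\begin{equation}\label{eq:goal}
\bE_w\nuc{\m S}\ge\frac\Lambda{16\tau}.
\end{equation}

\subsection{A dual witness}
Let $(\sigma_\alpha,\m u_\alpha,\m v_\alpha)$ run over the singular triples with $\sigma_\alpha>0$ of all the matrices $\m B_x$, and let $x(\alpha)$ be the index of the corresponding matrix. As $\sigma_\alpha\le1$, there is a unique integer $j(\alpha)\ge1$ with
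\[
\tau<2^{j(\alpha)}\sigma_\alpha\le2\tau .
\]
Discard the triples with $j(\alpha)>J$. There are at most $Dk$ of them and each has $\sigma_\alpha\le2^{-J}\tau$, so they contribute at most $400DJ4^{-J}k\le\Lambda/2$ to $\Lambda$. From now on $\alpha$ ranges over the remaining triples.

Let $\chi_\alpha$ be the indicator of $\{|\xi_{x(\alpha)}|=2^{j(\alpha)}\}$, and put $p_\alpha:=\bE\chi_\alpha=4^{-j(\alpha)}$. Then
\begin{equation}\label{eq:mu}
\frac{\sigma_\alpha^2}{4\tau^2}\le p_\alpha\le\frac{\sigma_\alpha^2}{\tau^2},\qquad\mu:=\sum_\alpha p_\alpha\ge\frac\Lambda{8\tau^2}.
\end{equation}
Define
\[
\m F:=\sum_\alpha\sgn(\xi_{x(\alpha)})\,\chi_\alpha\,\m u_\alpha\m v_\alpha^T .
\]
The variables $\xi_x$ are symmetric and pairwise independent, and distinct singular vectors of one matrix are orthogonal. Therefore
\begin{equation}\label{eq:moments}
\bE\langle\m S,\m F\rangle=\sum_\alpha p_\alpha2^{j(\alpha)}\sigma_\alpha\ge\tau\mu,\qquad
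\bE\frobn{\m F}^2=\mu,\qquad
\bE\frobn{\m S}^2=J\Lambda\le8J\tau^2\mu .
\end{equation}
The functions $\chi_\alpha$ and all entries of $\m S$ and $\m F$ lie in the space that $w$ sparsifies.

\subsection{The witness is almost a contraction}
At a point of $\Omega$, let $\nu:=\sum_\alpha\chi_\alpha$. Let $\m F_1$ and $\m F_2$ have as columns the $\nu$ vectors $\sgn(\xi_{x(\alpha)})\m u_\alpha$ and $\m v_\alpha$, respectively, for which $\chi_\alpha=1$. Then $\m F=\m F_1\m F_2^T$. With $\m N:=\m F_1\m F_1^T=\sum_\alpha\chi_\alpha\m u_\alpha\m u_\alpha^T$, we have
\[
\frobn{\m F_1^T\m F_1-\m I_\nu}^2=\frobn{\m N}^2-\nu .
\]
By \eqref{eq:mu}, the matrix $\bE\m N$ has trace $\mu$ and satisfies $\bE\m N\preceq\epsilon\sum_x\m B_x\m B_x^T\preceq\epsilon\m I$. Pairwise independence gives
\[
\bE\frobn{\m N}^2=\mu+\sum_{x(\alpha)\ne x(\alpha')}p_\alpha p_{\alpha'}\langle\m u_\alpha,\m u_{\alpha'}\rangle^2\le\mu+\frobn{\bE\m N}^2\le(1+\epsilon)\mu .
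\]
Lemma \ref{lem:BSS} now yields $\bE_w\frobn{\m N}^2\le(1+\epsilon)^2\mu$ and $\bE_w\nu=\sum_\alpha\bE_w\chi_\alpha^2\ge(1-\epsilon)\mu$. The same argument applies to $\m F_2$, using $\sum_x\m B_x^T\m B_x\preceq\m I$. Hence
\begin{equation}\label{eq:gram}
\bE_w\frobn{\m F_i^T\m F_i-\m I_\nu}^2\le4\epsilon\mu,\qquad i=1,2 .
\end{equation}

Let $\bar{\m F}$ be obtained from $\m F$ by lowering every singular value larger than one to one. Since
\[
\begin{bmatrix}\m 0&\m F\\ \m F^T&\m 0\end{bmatrix}\preceq\frac12\begin{bmatrix}\m F_1\\ \m F_2\end{bmatrix}\begin{bmatrix}\m F_1\\ \m F_2\end{bmatrix}^T,
\]
for $j\le\nu$ the number $\sigma_j(\m F)$ is at most the $j$th largest eigenvalue of $\frac12(\m F_1^T\m F_1+\m F_2^T\m F_2)$. This is the inequality of Bhatia and Kittaneh \cite{BK}. Consequently,
\[
\frobn{\m F-\bar{\m F}}\le\big\|\tfrac12(\m F_1^T\m F_1+\m F_2^T\m F_2)-\m I_\nu\big\|_{\mathrm F},
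\]
and \eqref{eq:gram} gives $\bE_w\frobn{\m F-\bar{\m F}}^2\le4\epsilon\mu$.

\subsection{Completing the proof}
By \eqref{eq:moments} and Lemma \ref{lem:BSS},
\[
\bE_w\langle\m S,\m F\rangle\ge\tau\mu\big(1-\epsilon\sqrt{8J}\big),\qquad\bE_w\frobn{\m S}^2\le16J\tau^2\mu .
\]
Since $\twon{\bar{\m F}}\le1$, the Cauchy--Schwarz inequality gives
\[
\bE_w\nuc{\m S}\ge\bE_w\langle\m S,\m F\rangle-\bE_w\langle\m S,\m F-\bar{\m F}\rangle
\ge\tau\mu\big(1-\epsilon\sqrt{8J}-8\sqrt{J\epsilon}\big)\ge\frac{\tau\mu}2,
\]
because $8\sqrt{J\epsilon}=0.4$ and $\epsilon\sqrt{8J}<0.01$. Together with \eqref{eq:mu}, this proves \eqref{eq:goal}. \qed

\section{Proof of Lemma \ref{lem:frame}}\label{app:frame}

\subsection{Parameters and the upper bound}
Lemma \ref{lem:condenser} gives $5^h\le\ell^{\log_25}\le\ell^{7/3}$ and $D\le2\ell n/r\le\ell2^\ell$. By the minimality of $J$, we have $2^J\le4^J/J\le3200\cdot5^hD$, so $J\lesssim\ell$. It follows that
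\[
Mb\lesssim DbJ^3\lesssim n\ell^4,\qquad\beta^{-1}\lesssim\ell^{10/3},\qquad K\lesssim\ell^{10/3}\log(2\ell)\lesssim\ell^{7/2}.
\]
Since $\m\phi^T\m\phi\preceq M\m I$, every $\m u\in\bR^n$ satisfies $\frac1M\sum_i\twon{\m\Phi_i\m u}^2\le\sum_x\twon{\m E_x\m u}^2=\twon{\m u}^2$. This is the first inequality in \eqref{eq:frame}.

\subsection{Matrices with orthonormal columns}
Let $\m U\in\bR^{n\times k}$ have orthonormal columns, where $1\le k\le r$. Put
\[
\m\Sigma:=\sum_x\m E_x\m U\m U^T\m E_x^T,\qquad\m G:=\max(\m\Sigma,1)^{-1/2},\qquad\m B_x:=\m G\m E_x\m U .
\]
Since $\twon{\m G}\le1$, we have $\sum_x\m B_x^T\m B_x\preceq\m I$. Also $\sum_x\m B_x\m B_x^T=\min(\m\Sigma,1)\preceq\m I$. By Lemma \ref{lem:condenser} and the choice of $J$,
\[
\Lambda=\psi(\m\Sigma)\ge5^{-h}k\ge800\,DJ4^{-J}k .
\]
Lemma \ref{lem:khintchine} therefore gives
\begin{equation}\label{eq:flat}
\frac1M\sum_i\nuc{\m\Phi_i\m U}\ge\frac1M\sum_i\nuc{\m G\m\Phi_i\m U}\ge\frac{5^{-h}k}{800J}=\beta k .
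\end{equation}

\subsection{General matrices}
For a matrix $\m W$ with $n$ rows and for $t>0$, let $s_{\m W}(t)$ be the $\lceil Mt\rceil$th singular value of $\diag(\m\Phi_1\m W,\dots,\m\Phi_M\m W)$. Then
\[
\int_0^\infty s_{\m W}(t)\,dt=\frac1M\sum_i\nuc{\m\Phi_i\m W},\qquad\int_0^\infty s_{\m W}(t)^2\,dt\le\frobn{\m W}^2 .
\]
Put $\theta:=\beta^2/4$. For $\m U$ as above, $s_{\m U}$ vanishes beyond $t=k$, and the Cauchy--Schwarz inequality gives $\int_0^{\theta k}s_{\m U}\le\sqrt\theta\,k=\beta k/2$. By \eqref{eq:flat},
\[
\int_{\theta k}^ks_{\m U}(t)\,dt\ge\frac{\beta k}2 .
\]
Now let $\m W\in\bR^{n\times r}$, and let $\m U_k$ contain its leading $k$ left singular vectors. From $\m W\m W^T\succeq\sigma_k(\m W)^2\m U_k\m U_k^T$ we get $s_{\m W}\ge\sigma_k(\m W)s_{\m U_k}$ pointwise. Dividing by $k$ and summing over $k\le r$, we obtain
\[
\frac\beta2\nuc{\m W}\le\sum_{k=1}^r\frac1k\int_{\theta k}^ks_{\m W}(t)\,dt
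\le\int_0^\infty s_{\m W}(t)\sum_{t\le k\le t/\theta}\frac1k\,dt
\le\Big(1+\ln\frac1\theta\Big)\frac1M\sum_i\nuc{\m\Phi_i\m W}.
\]
By the definition of $K$ in \eqref{eq:Phi}, this proves the second inequality in \eqref{eq:frame}. \qed

\end{document}
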